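\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}{Algorithm}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}{{i+1/2}}
\newcommand{\im}{{i-1/2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tE}{\widetilde E}
\newcommand{\uP}{\underline{\Phi}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The sharp convergence rate through shocks]{High-order entropy stable schemes converge through shocks at the sharp rate $p/(p+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the convergence rate of a family of semi-discrete entropy stable difference schemes, of any odd order $p\geq3$, for scalar conservation laws with uniformly convex flux. The schemes combine an entropy conservative flux with linear dissipation of order $p$, and may include an ENO diffusion term. They have a fixed stencil and no mesh-dependent parameter. For all data of bounded variation, and at any positive time, the $L^1$ error is $O(h^{p/(p+1)})$, and this exponent is sharp. The rate thus exceeds Kuznetsov's $h^{1/2}$ and approaches first order as $p$ grows. Along characteristics which meet no singularity the error is $O(h^p)$. If the dissipation coefficient is above a threshold fixed by the data, nothing is assumed about the computed solution. The proof replaces total variation bounds and comparison principles by a regularity estimate at points where the primitive of the computed solution is touched from below.
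\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

A difference scheme for the conservation law
\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,\qquad u(x,0)=u_0(x),
\end{equation}
has \emph{order} $p$ if its truncation error on smooth solutions is $O(h^p)$. Solutions of \eqref{eq:cl} do not stay smooth, so the order alone does not tell us the error of an actual computation. In this paper we find that error for schemes of arbitrarily high order. We assume that $u_0$ is $1$-periodic with finite variation ${\rm TV}(u_0)$ over a period, and that
\[
f\in C^2(\R),\qquad 0<f_-\leq f''\leq f_+ .
\]
The entropy solution is denoted by $u$.

\subsection{The schemes}
Let $p=2q-1\geq3$, let $1/h$ be an integer, and put $x_i=ih$ and $\Delta w_i=w_{i+1}-w_i$. We consider
\begin{equation}\label{eq:scheme}
\frac{du_i}{dt}+\frac{F_\ip-F_\im}{h}=0,\qquad
F_\ip=F^*_\ip-\alpha(-1)^{q-1}\Delta^pu_{i-q+1}-c_\ip .
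\end{equation}
The flux has three parts.

\begin{description}
\item[Transport] $F^*$ is the flux of order $2q$ which conserves the square entropy \cite{Tad87,LMR02}:
\[
F^*_\ip=\sum_{r=1}^q\beta_r\sum_{j=0}^{r-1}\bar f(u_{i-j},u_{i-j+r}),\qquad
\bar f(y,z)=\int_0^1f\bigl(y+\theta(z-y)\bigr)\,d\theta .
\]
The $\beta_r$ are the coefficients of the central difference of order $2q$,
\[
Dw(x)=\frac1{2h}\sum_{r=1}^q\beta_r\bigl(w(x+rh)-w(x-rh)\bigr).
\]
\item[Linear dissipation] The coefficient $\alpha>0$ is a constant. Up to a positive factor, $(-1)^{q-1}\Delta^pu_{i-q+1}$ is the interface jump of the linear reconstruction of order $p$, that is, of WENO with its ideal weights.
\item[Nonlinear dissipation] The last term is arbitrary, subject to
\begin{equation}\label{eq:c}
c_\ip\,\Delta u_i\geq0,\qquad |c_\ip|\leq\kappa\max_{|j-i|\leq q}|u_j-u_i|^2
\end{equation}
with a constant $\kappa$. It may vanish.
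\end{description}

The main example of \eqref{eq:c} comes from the ENO procedure \cite{HEOC87}. Let $u^\pm_\ip$ be the interface values of the ENO reconstruction, or interpolation, of order $p$. Fjordholm, Mishra and Tadmor \cite{FMT13} proved the \emph{sign property} and the accompanying upper bound: $u^+_\ip-u^-_\ip$ lies between $0$ and ${\sf C}_p\Delta u_i$. Therefore
\begin{equation}\label{eq:eno}
c_\ip=\nu\,|\Delta u_i|\,\bigl(u^+_\ip-u^-_\ip\bigr),\qquad \nu\geq0,
\end{equation}
satisfies \eqref{eq:c} with $\kappa=\nu{\sf C}_p$. This is the diffusion term of the TeCNO schemes \cite{FMT12}, with a coefficient proportional to the local jump.

The initial values $u_i(0)$ are the cell averages, or the right-continuous point values, of $u_0$. By a solution we mean periodic, locally absolutely continuous functions $u_i(t)$ which satisfy \eqref{eq:scheme} and \eqref{eq:c} for almost every $t$. This includes Filippov solutions for the discontinuous term \eqref{eq:eno}. We write $u_h(x,t)=u_i(t)$ for $x\in[x_\im,x_\ip)$.

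\subsection{The convergence rate}
Kuznetsov \cite{Kuz76} showed that monotone schemes have $L^1$ error $O(h^{1/2})$ for data of bounded variation, and \c Sabac \cite{Sab97} showed that this is sharp for nonlinear fluxes as well. Better rates are known for piecewise smooth solutions \cite{TZ97,TT99} and for methods which move the mesh \cite{Luc86}. The theory of Nessyahu and Tadmor \cite{NT92} reaches some higher-order methods, but it needs a one-sided Lipschitz bound and again gives $h^{1/2}$ in $L^1$. For \emph{linear} equations, Fourier analysis gives the exponent $p/(p+1)$ \cite{Hed68,BTW75}.

For high-order entropy stable methods, the results beyond shock formation rest on compactness. Hyperviscosity was treated in \cite{Tad04}, TeCNO schemes in \cite{Fjo16,CF20}, and damped discontinuous Galerkin methods in \cite{WS26}, in each case assuming an $L^\infty$ bound. Li and Wu \cite{LW26} recently settled the ENO--TV conjecture of \cite{Fjo16}, and announced a compactness theory for TeCNO schemes of all orders. Such arguments give no rate. We know of no estimate better than $h^{1/2}$, for a nonlinear flux and general data of bounded variation, for a difference scheme of order three or higher. Our main result provides one.

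\begin{theorem}[The convergence rate]\label{thm:main}
There is a constant $C_*$, depending only on $p$, $f_\pm$ and $\kappa$, with the following property. If
\begin{equation}\label{eq:alpha}
\alpha\geq C_*\bigl(\|u_0\|_{L^\infty}+|f'(0)|\bigr),
\end{equation}
then $|u_h|\leq\alpha$ for all $h$ and $t$, and for every $T>0$,
\begin{equation}\label{eq:L1}
\|u_h(\cdot,T)-u(\cdot,T)\|_{L^1(0,1)}\leq C\,h^{p/(p+1)} .
\end{equation}
More generally, for $1\leq\gamma<\infty$ and $\gamma\neq1+1/p$,
\begin{equation}\label{eq:Lg}
\|u_h(\cdot,T)-u(\cdot,T)\|_{L^\gamma(0,1)}\leq C\,h^{\min\{p/(p+1),\,1/\gamma\}} .
\end{equation}
The constant $C$ depends only on $p,f,\alpha,\kappa,\gamma,T$ and ${\rm TV}(u_0)$. For arbitrary $\alpha>0$ the same estimates hold, with $C$ depending also on a bound for $|u_h|$ on $[0,T]$.
\end{theorem}

\begin{theorem}[The rate is sharp]\label{thm:sharp}
Let $\alpha,T>0$. There is $c_0>0$ such that, for every small $h$, some smooth $u_0$ with $|u_0|\leq h^{p/(p+1)}$ and $|u_0'|\leq1$ gives
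\[
\|u_h(\cdot,T)-u(\cdot,T)\|_{L^1(0,1)}\geq c_0\,h^{p/(p+1)} .
\]
\end{theorem}

\begin{remark}
The rate is $3/4$ at third order and $5/6$ at fifth order. The solution may contain infinitely many shocks and centered rarefactions, with arbitrary interactions. For $\gamma>1+1/p$, and in particular in $L^2$, the bound \eqref{eq:Lg} has the order of best approximation of a single jump in the middle of a cell.
\end{remark}

\subsection{Accuracy away from shocks}
The oscillations which \eqref{eq:scheme} may create at a shock do not lower its order elsewhere.

\begin{theorem}[Full order in smooth regions]\label{thm:smooth}
Let $f$ be smooth, let $c$ be given by \eqref{eq:eno}, and let $u_i(0)=u_0(x_i)$. Assume \eqref{eq:alpha}, or just that $u_h$ is bounded uniformly in $h$. Suppose that $u$ is smooth in a neighborhood, relative to $\R\times[0,T]$, of a characteristic segment $x=X(t)$, $0\leq t\leq T$. Then there are $\rho,C>0$ such that
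\[
\sum_{|x_i-X(T)|\leq\rho}h\,|u_i(T)-u(x_i,T)|^2\leq Ch^{2p}.
\]
\end{theorem}

The proofs start from an idea of De Lellis, Otto and Westdickenberg \cite{DOW04}. They showed that one entropy inequality makes the primitive of a weak solution a viscosity solution of the Hamilton--Jacobi equation, by exploiting a quartic term at points of contact from below; see also \cite{Pan94,LO18}. We turn this mechanism into a weighted energy estimate for the scheme, and iterate it over scales in the manner of improvement of flatness \cite{Sav07}. A wave of amplitude $s$ feels the dissipation at the length $hs^{-1/p}$, over the time $hs^{-1-1/p}$. The iteration continues until this time is of order one, which happens at $s\approx h^{p/(p+1)}$.

Section \ref{sec:prelim} contains the weighted entropy inequality, and Section \ref{sec:contact} the iteration. In Section \ref{sec:char} we construct approximate backward characteristics, which play the role of those of Dafermos \cite{Daf77}, and we prove the bound on $u_h$. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Section \ref{sec:rate}, and Theorem \ref{thm:smooth} in Section \ref{sec:smooth}.

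\section{A weighted entropy inequality}\label{sec:prelim}

We may assume $f(0)=0$. In the proof of Theorem \ref{thm:main} we may also replace $u_0$ by $u_h(\cdot,0)$. This increases neither the supremum nor the variation. By $L^1$ contraction, it changes $u(\cdot,T)$ by $O(h)$ in $L^1$, hence by $O(h^{1/\gamma})$ in $L^\gamma$. Finally, the scaling
\begin{equation}\label{eq:scaling}
u\mapsto u/B,\qquad t\mapsto Bt,\qquad f\mapsto B^{-2}f(B\,\cdot),\qquad\alpha\mapsto\alpha/B
\end{equation}
preserves the scheme, $f_\pm$ and $\kappa$. We therefore work under the hypothesis
\begin{equation}\label{eq:bound}
|u_h|\leq1\quad\text{for }0\leq t\leq T,
\end{equation}
and deduce it from \eqref{eq:alpha} in Section \ref{sec:bounded}. All times at which $u_h$ is evaluated lie in $[0,T]$. Constants $C$ may depend on $p,f_\pm,\alpha,\kappa$ and on a bound for $|f'(0)|$. Before Section \ref{sec:rate} they do not depend on $T$ or ${\rm TV}(u_0)$.

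Let $U$ be a continuous, piecewise linear primitive of $u_h$, normalized so that $\frac{d}{dt}U(x_\ip,t)=-F_\ip$. Let $V(\cdot,0)=U(\cdot,0)$ and let $V$ be given by the Hopf--Lax formula
\begin{equation}\label{eq:HL}
V(y,t)=\min_x\Bigl\{V(x,t')+(t-t')f^*\Bigl(\frac{y-x}{t-t'}\Bigr)\Bigr\},\qquad 0\leq t'<t,
\end{equation}
where $f^*$ is the Legendre transform of $f$. Then $V_x=u$, $V_t=-f(u)$, and $V(x,t)-x^2/(2f_-t)$ is concave in $x$; see \cite[\S3.3--3.4]{Eva10}.

\medskip\noindent
{\bf Notation}. A \emph{plane of slope $k$} is a function $A(x,t)=kx-f(k)t+{\rm const}$. Given such a plane, we write
\[
a=f'(k),\qquad E=U-A,\qquad e=E_x=u_h-k,\qquad f_k(z)=f(k+z)-f(k)-az .
\]
Let $H$ be the $q$-th power of the operator $w\mapsto2w-w(\cdot+h)-w(\cdot-h)$.
\medskip

When $f(u)=u$, the flux $F^*_\ip$ equals $DU(x_\ip)$. Hence \eqref{eq:scheme} reads
\begin{equation}\label{eq:E}
E_t+aDE+\frac\alpha hHE=-P,\qquad P_\ip=\sum_{r}\beta_r\sum_{j=0}^{r-1}\bar f_k(e_{i-j},e_{i-j+r})-c_\ip .
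\end{equation}
This holds at the interfaces, and for all $x$ if $P$ is interpolated linearly.

Let $\Psi(z)=\int_0^zf_k$ and $\bar g(y,z)=y\bar f_k(y,z)-\Psi(y)=z\bar f_k(y,z)-\Psi(z)$. The sign condition in \eqref{eq:c} gives
\begin{equation}\label{eq:Q}
e_i(P_\ip-P_\im)\geq Q_\ip-Q_\im,\qquad
Q_\ip=\sum_{r}\beta_r\sum_{j=0}^{r-1}\bar g(e_{i-j},e_{i-j+r})-e_ic_\ip .
\end{equation}
Put $g(z)=\bar g(z,z)$, $e_i^*=\max_{|j-i|\leq q}|e_j|$ and $o_i=\max_{|j-i|\leq q}|e_j-e_i|$. Since $|f_k'(z)|\leq f_+|z|$, the upper bound in \eqref{eq:c} gives
\begin{equation}\label{eq:cons}
|P_\ip-f_k(e_i)|\leq Ce_i^*o_i,\qquad |Q_\ip-g(e_i)|\leq C(e_i^*)^2o_i .
\end{equation}
Convexity will be used through the inequality
\begin{equation}\label{eq:quartic}
zg(z)-\frac{z^2}2f_k(z)=\frac z2\int_0^zw(z-w)f_k''(w)\,dw\geq\frac{f_-}{12}z^4 .
\end{equation}

The next lemma describes how a weight interacts with the linear terms.

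\begin{lemma}\label{lem:algebra}
For every finitely supported sequence $\psi$,
\[
\sum_i\psi_ie_i\,(ahDe+\alpha He)_i=\alpha\sum_i\psi_i(\Delta^qe_i)^2-\frac a2\sum_i(hD\psi)_ie_i^2-\mathcal R .
\]
Here $\mathcal R$ is a fixed finite combination, with coefficients $O(|a|+\alpha)$ and bounded index shifts, of the sums
\[
\sum\Delta^m\psi\,\Delta^qe\,\Delta^{q-m}e\quad(1\leq m\leq q),\qquad
\sum\Delta^m\psi\,(\Delta^{2q-m}e)\,e\quad(q<m\leq2q).
\]
\end{lemma}

\begin{proof}
Represent the sum $\sum_i\psi_ie_{i+j}e_{i+l}$ by the monomial $y^jz^l$. With $d(y)=\frac12\sum_r\beta_r(y^r-y^{-r})$, the form $-\mathcal R$ is represented by the Laurent polynomial
\[
\frac a2\bigl(d(y)+d(z)-d(yz)\bigr)+\alpha\bigl((2-y-y^{-1})^q-(y-1)^q(z-1)^q\bigr).
\]
Both parts vanish when $yz=1$. Both vanish to order $2q$ at $(1,1)$, because $d(\exp\xi)=\xi+O(\xi^{2q+1})$. So each is $w=yz-1$ times a Laurent polynomial vanishing to order $2q-1$ at $(1,1)$. The ideal of this point is generated by $w$ and $y-1$. Hence each part lies in the ideal generated by $w^m(y-1)^{2q-m}$, $1\leq m\leq2q$. If $m<q$, substitute $y-1=w-y(z-1)$ in $q-m$ of the factors. This gives multiples of $w^{m'}(y-1)^q(z-1)^{q-m'}$ with $m\leq m'\leq q$. Summation by parts turns each factor $w$ into a difference of $\psi$.
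\end{proof}

Let $\psi(x,t)\geq0$ have compact support in $x$, and put $\psi_i=\psi(x_i,t)$. Differencing \eqref{eq:E}, multiplying by $\psi_ie_i$, and using \eqref{eq:Q} and Lemma \ref{lem:algebra}, we obtain
\begin{equation}\label{eq:weighted}
\frac d{dt}\sum_ih\psi_i\frac{e_i^2}2+\alpha\sum_i\psi_i(\Delta^qe_i)^2
\leq\sum_ih(\psi_t+aD\psi)_i\frac{e_i^2}2+\sum_i\Delta\psi_i\,Q_\ip+\mathcal R .
\end{equation}
Intermediate differences are controlled by a standard interpolation inequality.

\begin{lemma}\label{lem:block}
If $I$ consists of $\Lambda\geq q$ consecutive indices and $0\leq l<q$, then
\[
\max_{i\in I}|\Lambda^l\Delta^le_i|^2\leq\frac{C}{\Lambda}\sum_{i\in I}\bigl(e_i^2+|\Lambda^q\Delta^qe_i|^2\bigr).
\]
\end{lemma}

\begin{proof}
Subtract the polynomial of degree less than $q$ which agrees with $e$ at the first $q$ indices. Repeated summation bounds the scaled differences of the remainder by the mean of $|\Lambda^q\Delta^qe|$. For the polynomial, use that the root mean square over $\Lambda$ equally spaced points of $[0,1]$ is equivalent to the $C^q[0,1]$ norm, uniformly in $\Lambda\geq q$.
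\end{proof}

\section{Contact points are regular}\label{sec:contact}

We shall choose a large integer $L$, and then a number $K$ which is large in terms of $L$. Until further notice, $C$ is independent of both, and $C_L$ may depend on $L$ but not on $K$.

\medskip\noindent
{\bf Notation}. Put $R=K^3$ and $\Theta=K^5$. The amplitude, length, time and height of \emph{level} $n\geq0$ are
\[
s_n=2^{-pn},\qquad\ell_n=2^nLh,\qquad\tau_n=\frac{\ell_n}{s_n}=Lh\,s_n^{-1-1/p},\qquad\delta_n=s_n\ell_n=Lh\,s_n^{1-1/p}.
\]
Note that $\delta_{n-1}=2^{p-1}\delta_n\geq4\delta_n$. The \emph{cylinder} of level $n$, slope $k$ and vertex $(x_0,t_0)$ is
\[
Z_n=\bigl\{(x,t):\ t\geq0,\ \ 0\leq t_0-t\leq4\Theta\tau_n,\ \ |x-X(t)|\leq4R\ell_n\bigr\},\qquad X(t)=x_0+a(t-t_0).
\]
It is \emph{admissible} if $n=0$, or $t_0>4\Theta\tau_n$, or $|e|\leq s_n/K^2$ almost everywhere on its section $t=0$.
\medskip

The following lemma is the core of the paper.

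\begin{lemma}\label{lem:key}
There are $L$, $C_0\geq36$ and $K_0$ such that the following holds for all $K\geq K_0$, $n\geq0$ and $|k|\leq2$. Suppose that $E\geq0$ on an admissible cylinder $Z_n$ of slope $k$. Let $\mathcal T$ be the set of $t\geq0$ in $[t_0-\tau_n,t_0]$ with $E(X(t),t)\leq K\delta_n$. Then
\begin{equation}\label{eq:key}
\sup_{t\in\mathcal T}\frac h{\ell_n}\sum e_i^2+\frac1{\tau_n}\int_{\mathcal T}\frac h{\ell_n}\sum\Bigl(\frac{\ell_n^q}{h^q}\Delta^qe_i\Bigr)^2dt\leq C_0s_n^2,
\end{equation}
where the sums run over $|x_i-X(t)|\leq3\ell_n$.
\end{lemma}

\begin{proof}
For $n=0$ the claim follows from $|e|\leq3$, with a constant $C_0=C_0(L)$. We assume it at level $n-1$ and prove it at level $n$.

\smallskip
\emph{Step 1: rescaling.} Measure $x,t,e,E,P,Q$ in the units $\ell_n,\tau_n,s,\delta_n,s^2,s^3$, where $s=s_n$, and replace $f_k(z)$ by $s^{-2}f_k(sz)$. Then \eqref{eq:cons} and \eqref{eq:quartic} are unchanged. The mesh size becomes $\eps=2^{-n}/L$, and $\eps^p/s=L^{-p}$. With $\partial=\Delta/\eps$ and $\mu=\alpha L^{-p}$, relations \eqref{eq:E} and \eqref{eq:weighted} become
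\begin{gather}
E_t+\frac asDE+\mu\eps^{-2q}HE=-P,\label{eq:Er}\\
\frac d{dt}\sum\eps\psi\frac{e^2}2+\mu\sum\eps\psi(\partial^qe)^2\leq\sum\eps\Bigl[\Bigl(\psi_t+\frac asD\psi\Bigr)\frac{e^2}2+\partial\psi\,Q\Bigr]+\frac{\mathcal R}s.\label{eq:Wr}
\end{gather}
The term $\mathcal R/s$ has the form given in Lemma \ref{lem:algebra}, with $\partial$ for $\Delta$, with $\sum\eps$ for $\sum$, and with bounded coefficients. A dot will denote the derivative $\partial_t+(a/s)\partial_x$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\Bigl|\frac as(Dw-w_x)\Bigr|+\mu\eps^{-2q}|Hw|\leq C\sup|\partial_x^{2q}w|,
\end{equation}
where the supremum is taken within distance $q\eps$.

Put $\xi=x-X(t)$. We use the moving blocks $B_j=\{j\leq\xi<j+1\}$, the enlarged blocks $B_j^+=B_{j-1}\cup B_j\cup B_{j+1}$, and the quantities
\[
b_j^2=\sum_{x_i\in B_j^+}\eps e_i^2,\qquad d_j^2=\sum_{x_i\in B_j^+}\eps(\partial^qe_i)^2 .
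\]
We drop $j$ when one block is considered. By Lemma \ref{lem:block},
\begin{equation}\label{eq:bd}
|\partial^le|\leq C(b+d)\quad\text{on }B^+,\qquad0\leq l<q .
\end{equation}
As $q\geq2$, this includes $l=1$.

\smallskip
\emph{Step 2: the weight.} Let $S$ be the centered cardinal B-spline of degree $q+1$. Let $\tE$ be the convolution of $\sum_iE(x_\ip,t)S((x-x_\ip)/\eps)$ with a fixed smooth probability density supported in $[-1/L,1/L]$. Define $\widetilde P$ in the same way. Then $\tE(x)$, $\tE_x(x)$ and $\widetilde P(x)$ are convex combinations of values of $E$, $e$ and $P$, respectively, within distance $C/L$ of $x$. The weights are at most $C_L\eps$. We take $L$ so large that these neighborhoods and all stencils have radius less than $1/4$.

The first and the $(q+1)$-th derivatives of the spline are splines with coefficients $e_i$ and $\partial^qe_i$. Further derivatives can be put on the density. Hence, within distance $1/2$ of $B$,
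\begin{equation}\label{eq:tE}
|\partial_x^m\tE|\leq C_Lb\quad(1\leq m\leq2q),\qquad|\partial_x^m\tE|\leq C_Ld\quad(q<m\leq2q).
\end{equation}
The smoothing commutes with lattice shifts, so \eqref{eq:Er} and \eqref{eq:taylor} give
\begin{equation}\label{eq:tEdot}
\dot{\tE}=-\widetilde P+O\bigl(C_L\min\{b,d\}\bigr),\qquad|\widetilde P|\leq C_Lb^2\qquad\text{on }B .
\end{equation}
Fix $M=4q+72$ and define $\psi=\omega^M$, where $\omega=\zeta_0\zeta_1\zeta_2$ and
\[
\zeta_0=\Bigl(3-\frac{\tE}K\Bigr)_+,\qquad\zeta_1=\Bigl(1-\frac{\xi^2}{R^2}\Bigr)_+,\qquad\zeta_2=\Bigl(1-\frac{t_0-t}\Theta\Bigr)_+ .
\]
Where $\psi>0$, put $\lambda=M/(K\zeta_0)$. Since $E\geq0$, we have $\zeta_0\leq3$ and $\lambda\geq1/K$ there. Elsewhere we set $\lambda\psi=0$.

\smallskip
\emph{Step 3: the induction hypothesis.} Consider a cylinder of level $n-1$ and slope $k$ whose vertex has $|\xi|\leq2R$ and $0\leq t_0-t\leq\Theta$. It is contained in $Z_n$, and it is admissible because $s_{n-1}\geq s_n$. In the present units $K\delta_{n-1}\geq4K$. So if $E\leq4K$ at the vertex, then $\sum\eps e^2\leq C_L$ within distance $3/2$, and $E$ varies by at most $C_L$ within distance $1$. Repeating this argument ten times gives, for large $K$,
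\begin{equation}\label{eq:chain}
|\xi|\leq R+1,\quad E(x,t)\leq3K\quad\Longrightarrow\quad|E(x',t)-E(x,t)|\leq C_L\quad\text{for }|x'-x|\leq10 .
\end{equation}

Call $B_j$ \emph{active} at time $t$ if $\psi(\cdot,t)$ does not vanish identically on $B_j^+$. Only active blocks contribute to the right side of \eqref{eq:Wr}. By \eqref{eq:chain}, $E\leq4K$ within distance $5$ of an active block. Apply the induction hypothesis with the axes $\xi=j-1,\dots,j+2$, and cover the time interval by $O(\Theta)$ intervals of length $\tau_{n-1}/\tau_n$. This yields
\begin{equation}\label{eq:active}
b_j\leq C_L\quad\text{on active blocks},\qquad\int\sum_{j\text{ active}}(1+d_j^2)\,dt\leq C_LR\Theta=C_LK^8 .
\end{equation}
In particular, $|\omega_x|\leq C_L/K$ within distance $1/2$ of an active block.

\smallskip
\emph{Step 4: the contribution of one block.} Let $W_j$ be the part of the right side of \eqref{eq:Wr} with $x_i\in B_j$, plus $\frac{f_-}{12}\sum_{B_j}\eps\lambda\psi e^4$.

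Suppose first that $B_j$ is active and $\omega<K^{-1/8}$ on $B_j$. Then $\lambda\psi$, $\dot\psi$ and the derivatives $\partial_x^m\psi$, $m\leq2q$, which enter $W_j$ are bounded by $C_LK^{-(M-2q)/8}\leq C_LK^{-9}$. In each term of degree higher than two in $e$, estimate two factors in the mean square and the others by \eqref{eq:bd}. We get
\begin{equation}\label{eq:marginal}
W_j\leq C_LK^{-9}(1+d^2).
\end{equation}

Suppose next that $\omega\geq K^{-1/8}$ somewhere on $B_j$; call such a block \emph{main}. Its neighbors are active. For large $K$, the three factors of $\omega$ are therefore at least $K^{-1/8}/6$ on $B_j^+$, and $\psi$ and $\lambda$ vary there by a factor at most $1+1/L$. Let $\bar\psi$ and $\bar\lambda$ be their maxima on $B_j^+$, and put
\[
\vartheta=\bar\lambda b+K^{1/8}/R .
\]
Then $\bar\lambda\leq CK^{-7/8}$ and $\vartheta\leq C_LK^{-7/8}$. Differentiate $\psi$ and use \eqref{eq:tE}. Each differentiated factor $\zeta_0$ or $\zeta_1$ gains $C_L\vartheta$, so
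\[
|\partial_x^m\psi|\leq C_L\vartheta\bar\psi\quad(1\leq m\leq q),\qquad|\partial_x^m\psi|\leq C_L(\bar\lambda d+\vartheta^2)\bar\psi\quad(q<m\leq2q).
\]
By \eqref{eq:taylor} and \eqref{eq:bd}, the contributions of $\mathcal R/s$ and of $(a/s)(D\psi-\psi_x)$ are thus at most
\begin{equation}\label{eq:linerr}
C_L\bar\psi\,\bigl(\vartheta d^2+\vartheta bd+\vartheta^2b^2\bigr).
\end{equation}

It remains to treat $\dot\psi e^2/2+\partial\psi\,Q$. By \eqref{eq:bd}, $e$ varies by at most $C(b+d)/L$ over the distance $C/L$. Together with \eqref{eq:cons} and \eqref{eq:tEdot}, this gives at each $x_i\in B_j$
\begin{align*}
\dot\psi&=\lambda\psi\bigl[f_k(e_i)+O\bigl((b+d)^2/L\bigr)+O(C_Ld)\bigr]+O(\bar\psi K^{1/8}/\Theta),\\
\partial\psi&=-\lambda\psi\bigl[e_i+O\bigl((b+d)/L\bigr)\bigr]+O(\bar\psi K^{1/8}/R),\\
Q_\ip&=g(e_i)+O\bigl((e_i^*)^2(b+d)/L\bigr).
\end{align*}
The implicit constants do not depend on $L$. By \eqref{eq:quartic}, the leading terms add up to at most $-\frac{f_-}{12}\lambda\psi e_i^4$. The term $O(C_Ld)$ contributes at most \eqref{eq:linerr}. Since $\sum_{B_j}\eps(e^*)^2\leq Cb^2$, we arrive at
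\[
\frac{W_j}{\bar\psi}\leq\frac CL\bar\lambda b^2(b+d)^2+CK^{1/8}\Bigl(\frac{b^2(b+d)}R+\frac{b^2}\Theta\Bigr)+C_L\bigl(\vartheta d^2+\vartheta bd+\vartheta^2b^2\bigr).
\]
Now use $b\leq C_L$ and the inequalities
\begin{gather*}
\vartheta bd\leq K^{-1/8}d^2+K^{1/8}\vartheta^2b^2,\qquad
K^{1/8}\vartheta^2b^2\leq CK^{-3/4}\bar\lambda b^4+2b^2/\Theta,\\
C_LK^{1/8}\Bigl(\frac{b^3}R+\frac{b^2}\Theta\Bigr)\leq\frac{b^4}{LK}+C_L\Bigl(\frac{K^{7/2}}{R^4}+\frac{K^{5/4}}{\Theta^2}\Bigr).
\end{gather*}
As $\bar\lambda\geq1/K$, we find for large $K$ that
\begin{equation}\label{eq:mainblock}
W_j\leq\frac CL\bar\psi\bar\lambda b^4+C_LK^{-1/8}\bar\psi d^2+C_LK^{-17/2}.
\end{equation}

\smallskip
\emph{Step 5: summation.} Summing over the main blocks, we have
\[
\sum_j\bar\psi\bar\lambda b^4\leq C\sum_i\eps\lambda\psi e^4,\qquad\sum_j\bar\psi d^2\leq C\sum_i\eps\psi(\partial^qe)^2 .
\]
Choose $L$ so that the first term of \eqref{eq:mainblock} is absorbed by the quartic term which we added to $W_j$. Then choose $K_0$ so that the second is absorbed by half the dissipation. With \eqref{eq:marginal}, we obtain
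\[
\frac d{dt}\sum\eps\psi e^2+\mu\sum\eps\psi(\partial^qe)^2\leq C_LK^{-17/2}\sum_{j\text{ active}}(1+d_j^2).
\]
Integrate from the time $\max\{0,t_0-\Theta\}$. At that time either $\psi=0$, or admissibility gives $\sum\eps\psi e^2\leq CRK^{-4}=C/K$. By \eqref{eq:active},
\[
\sup_t\sum\eps\psi e^2+\int\sum\eps\psi(\partial^qe)^2\,dt\leq C_LK^{-1/2}.
\]
For $t\in\mathcal T$ and $|\xi|\leq3$, \eqref{eq:chain} shows that $\tE\leq2K$, so $\psi\geq1/2$. Hence \eqref{eq:key} holds with $C_LK^{-1/2}$ in place of $C_0$. This is less than $C_0$ if $K_0$ is large. None of the choices depends on $n$.
\end{proof}

We fix $L$ and $C_0$. We also fix $K\geq K_0$, large compared with the finitely many constants $C_L$ which appear below.

\medskip\noindent
{\bf Notation}. The vertex $(x_0,t_0)$ of a cylinder $Z_n$ of slope $k$ is a \emph{contact point} of $Z_n$ if
\[
E(x_0,t_0)\leq\min_{Z_n}E+\tfrac12K\delta_n .
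\]
It is \emph{$n$-regular with slope $k$} if
\[
|k|\leq2\qquad\text{and}\qquad\int_{|x-x_0|\leq2\ell_n}e(x,t_0)^2\,dx\leq C_0s_n^2\ell_n .
\]

\begin{corollary}\label{cor:contact}
Let $(x_0,t_0)$ be a contact point of an admissible cylinder $Z_n$ of any slope $k$. Then it is $n$-regular with slope $k$, and
\begin{equation}\label{eq:back}
E(X(t),t)\leq E(x_0,t_0)+C_L\delta_n\qquad\text{for }\max\{0,t_0-\tau_n\}\leq t\leq t_0 .
\end{equation}
\end{corollary}

\begin{proof}
If $|k|>2$, then $e$ has one sign and $|e|>1$. So $E(\cdot,t_0)$ drops by $4R\ell_n>K\delta_n$ on one side of $x_0$, which is impossible. Normalize $\min_{Z_n}E=0$. Then $t_0\in\mathcal T$, and \eqref{eq:key} gives regularity.

Now use the units of the preceding proof. For $t\in\mathcal T$ we have $b_0\leq C_L$. Hence $|\tE-E|\leq C_L$ at $(X(t),t)$, and $|\dot{\tE}|\leq C_L$ there by \eqref{eq:tEdot}. Thus \eqref{eq:back} holds as long as $[t,t_0]\subset\mathcal T$. Since $K/2+C_L<K$, continuity extends it to the whole interval.
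\end{proof}

\section{Approximate characteristics}\label{sec:char}

\subsection{Moving forward}
Estimate \eqref{eq:back} lets us move backward in time at a small cost in $E$. Its forward counterpart holds over time intervals of any length.

\begin{lemma}\label{lem:forward}
Let $(x_0,t_0)$ be $n$-regular with slope $k_0$. Let $E$ and $X$ correspond to a slope $k$ with $|k-k_0|\leq s_n$. For every $t_1\geq t_0$ there is $x_1$ such that
\[
|x_1-X(t_1)|\leq\ell_n,\qquad E(x_1,t_1)\leq E(x_0,t_0)+C_L\delta_n .
\]
\end{lemma}

\begin{proof}
Let $\varrho'=(h/\varrho)^p$, $\varrho(0)=\ell_n$, and put $r(t)=\varrho(\min\{t-t_0,t_1-t\})$ and $\eta=h/r$. Then $|r'|=\eta^p$ and
\begin{equation}\label{eq:eta}
\int_{t_0}^{t_1}\eta^{2p}\,dt\leq2\int_{\ell_n}^\infty(h/r)^p\,dr\leq\delta_n .
\end{equation}
Let $\chi$ be the multiple of $(1-\xi^2)_+^M$ with integral one, and define
\[
\psi=\frac1r\chi\Bigl(\frac{x-X}r\Bigr),\qquad Y=\int E\psi\,dx,\qquad I=\sum h\psi_ie_i^2,\qquad J=\sum h\psi_i(\Delta^qe_i)^2 .
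\]
Recall that $M\geq2p$. For any $\theta>0$ and $|\xi-\xi'|\leq\Lambda\eta$,
\begin{equation}\label{eq:chi}
\begin{gathered}
|\chi(\xi')-\chi(\xi)|+\eta|\chi'(\xi')|+\eta\chi(\xi')\leq\theta\chi(\xi)+C_{\theta,\Lambda}\eta^{2p},\\
|\chi^{(p)}(\xi')|^2\leq C_\Lambda\bigl(\chi(\xi)+\eta^{2p}\bigr).
\end{gathered}
\end{equation}
Call a quantity \emph{negligible} if it is at most $\theta I+C_\theta\eta^{2p}$ for every $\theta>0$. Since $|e|\leq4$, shifting $\psi$ by boundedly many cells in a sum $\sum h\psi(e^*)^2$ causes a negligible change. Every term on the right of \eqref{eq:weighted} contains a derivative or a difference of $\psi$, multiplied by a quantity bounded by nearby values of $Ce^2$. Multiplying \eqref{eq:weighted} by $h$ and using \eqref{eq:chi}, we conclude that
\begin{equation}\label{eq:IJ}
\tfrac h2I'+\alpha J\quad\text{is negligible.}
\end{equation}

Let $\Xi(x)=\int_{-\infty}^x\psi$. From \eqref{eq:E} and an integration by parts,
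\[
Y'=-\int P\psi\,dx+\int e\Bigl[\frac{r'}r(x-X)\psi-a(D\Xi-\psi)+\frac\alpha hH\Xi\Bigr]dx .
\]
By Taylor's formula, \eqref{eq:chi} and the Cauchy--Schwarz inequality, the last integral is at most $C\eta^p(I+\eta^{2p})^{1/2}$. So it is negligible. By \eqref{eq:cons}, the first term is at most $-\frac12f_-I+C\sum h\psi_ie_i^*o_i$, up to a negligible quantity. Lemma \ref{lem:block} on blocks of $\Lambda$ cells gives, with \eqref{eq:chi},
\[
\sum h\psi_io_i^2\leq C\Lambda^{-2}I+C_\Lambda(J+\eta^{2p}).
\]
Taking $\Lambda$ large, we obtain $Y'\leq-\frac14f_-I+C_1J+C\eta^{2p}$. By \eqref{eq:IJ},
\[
\frac d{dt}\Bigl(Y+\frac{C_1h}{2\alpha}I\Bigr)\leq C\eta^{2p}.
\]
Regularity gives $Y(t_0)\leq E(x_0,t_0)+C_L\delta_n$ and $hI(t_0)\leq C_Lhs_n^2\leq C_L\delta_n$. By \eqref{eq:eta}, $Y(t_1)\leq E(x_0,t_0)+C_L\delta_n$. Finally, $Y(t_1)$ is an average of $E(\cdot,t_1)$ over $|x-X(t_1)|\leq\ell_n$.
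\end{proof}

\subsection{Moving backward}
Fix $y\in\R$ and $T^*\geq T+K^7\tau_0$, and define
\[
\phi(x,t)=-(T^*-t)f^*\Bigl(\frac{y-x}{T^*-t}\Bigr),\qquad\Phi=U-\phi,\qquad\uP(t)=\min_x\Phi(x,t).
\]
With $V$ in place of $U$, the minimum would not depend on $t$, by \eqref{eq:HL}. We show that $\uP$ is almost constant.

\medskip\noindent
{\bf Notation}. The \emph{ray} of $(x,t)$ is the line joining it to $(y,T^*)$. Its \emph{foot} is its position at time $0$. Its speed is $f'(k)$, where $k=k(x,t)=\phi_x(x,t)$. Let $n(t)$ be the largest $n$ with $K^7\tau_n\leq\min\{t,T^*-t\}$, and let $n(t)=0$ if there is none.
\medskip

The tangent plane $A$ of $\phi$ at $(x,t)$ is a plane of slope $k(x,t)$, and it touches $\phi$ along the whole ray $X(\cdot)$. Since $0<(f^*)''\leq1/f_-$,
\begin{equation}\label{eq:curv}
0\leq(\Phi-E)(x',t')=(A-\phi)(x',t')\leq\frac{|x'-X(t')|^2}{2f_-(T^*-t')} .
\end{equation}
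If $K^7\tau_n\leq T^*-t$, the right side is at most $8\delta_n/(f_-K)\leq\delta_n$ on the cylinder $Z_n$ with vertex $(x,t)$ and slope $k(x,t)$.

\begin{algorithm}[One backward move]\label{alg:move}
Let $(x,t)$ be given, with $t>0$. Let $n$ be a level such that $K^7\tau_n\leq T^*-t$ and the cylinder $Z_n$ with vertex $(x,t)$ and slope $k(x,t)$ is admissible.
\begin{itemize}
\item If $(x,t)$ is a contact point of $Z_n$, follow its ray backward for the time $\min\{\tau_n,t\}$. This is a \emph{step}.
\item Otherwise, go to a minimum point of $E$ on $Z_n$. This is a \emph{jump}.
\end{itemize}
\end{algorithm}

By \eqref{eq:back} and \eqref{eq:curv}, the two moves have the following effects.
\begin{equation}\label{eq:moves}
\begin{aligned}
&\text{A step raises $\Phi$ by at most $C_L\delta_n$ and keeps the foot.}\\
&\text{A jump lowers $\Phi$ by at least $\delta_n$ and moves the foot by at most $\frac{4R\ell_nT^*}{T^*-t}$.}
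\end{aligned}
\end{equation}
Only finitely many levels are possible, and $\Phi$ is bounded below. So any sequence of moves reaches $t=0$ after finitely many of them. The choice $n=n(t)$ is always allowed. With this choice, a move which starts at $t\geq K^7\tau_0$ ends at a time at least $t/2$.

From now on, $C$ may depend on $L$ and $K$, while $C_L$ remains independent of $K$.

\begin{lemma}\label{lem:min}
\mbox{}
\begin{itemize}
\item[(a)] If $0\leq n\leq n(t)$ and $\Phi(x,t)\leq\uP(t)+\frac14K\delta_n$, then $(x,t)$ is $n$-regular with slope $k(x,t)$.
\item[(b)] If $0\leq n\leq\min\{n(t_0),n(t_1)\}$, then $|\uP(t_1)-\uP(t_0)|\leq C\delta_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that (a) holds at level $n$. Lemma \ref{lem:forward} at a minimum point of $\Phi(\cdot,t_0)$, together with \eqref{eq:curv}, gives
\begin{equation}\label{eq:upper}
\uP(t_1)\leq\uP(t_0)+C_L\delta_n\qquad\text{if }t_0\leq t_1\text{ and }n\leq\min\{n(t_0),n(t_1)\}.
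\end{equation}
We prove (a) by induction. For $n=0$ we only need $|k|\leq2$. This follows as in Corollary \ref{cor:contact}, because $E\geq\uP(t)-\delta_0$ on the top section of $Z_0$. Let $n\geq1$. Every $(x',t')\in Z_n$ has $n(t')\geq n-1$. By \eqref{eq:curv} and by \eqref{eq:upper} at level $n-1$,
\[
E(x',t')\geq\uP(t')-\delta_n\geq\uP(t)-C_L\delta_n\geq E(x,t)-\tfrac12K\delta_n .
\]
So $(x,t)$ is a contact point, and Corollary \ref{cor:contact} applies. This proves (a) and \eqref{eq:upper}.

For the other half of (b), let $t_0<t_1$. Start at a minimum point of $\Phi(\cdot,t_1)$ and apply Algorithm \ref{alg:move} with the levels $n(t)$, until a time $t'\leq t_0$ is first reached. All levels used are at least $n$. A step of level $j$ starts at a time with $\min\{t,T^*-t\}<K^7\tau_{j+1}$. Therefore
\begin{equation}\label{eq:count}
\text{there are at most $C$ steps of each level.}
\end{equation}
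Summing a geometric series, we get $\uP(t')\leq\uP(t_1)+C\delta_n$. Since $n(t')\geq n-1$, \eqref{eq:upper} gives $\uP(t_0)\leq\uP(t')+C\delta_n$.
\end{proof}

Take $T^*=T+K^7\tau_0=T+O(h)$. Then $\uP(0)=V(y,T^*)=V(y,T)+O(h)$, and $\uP(T)=U(y,T)+O(h)$ because $U(\cdot,T)$ is Lipschitz. Lemma \ref{lem:min}(b) with $n=0$, applied at each final time in $[0,T]$, yields
\begin{equation}\label{eq:UV}
|U-V|\leq Ch\qquad\text{on }\R\times[0,T].
\end{equation}
The constant does not depend on $T$.

\subsection{The computed solution is bounded}\label{sec:bounded}
A second use of Lemma \ref{lem:key} converts \eqref{eq:UV} into pointwise information.

\begin{lemma}\label{lem:point}
Given $C_1,\theta>0$, there is $\Lambda$ with the following property. Let $|k|\leq1$, and let $Z$ be the set of $(x,t)$ with $t\geq0$, $|x-x_0|\leq\Lambda h$ and $0\leq t_0-t\leq\Lambda h$. If $\osc_ZE\leq C_1h$, and $|e|\leq1/\Lambda$ on $Z\cap\{t=0\}$, then $|e(x_0,t_0)|\leq\theta$.
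\end{lemma}

\begin{proof}
Choose $n$ with $C_0s_n^2\ell_n/h=C_0L2^{(1-2p)n}\leq\theta^2$, and then $K'\geq K_0$ with $K'\delta_n\geq C_1h$. Neither choice depends on $h$. For large $\Lambda$, the cylinder $Z_n$ formed with $K'$ is admissible and lies in $Z$. Apply Lemma \ref{lem:key}, with $K'$, to $E-\min_ZE$.
\end{proof}

Now assume \eqref{eq:alpha}, with $C_*>1$, and scale by $B=\alpha$ in \eqref{eq:scaling}. Then $\alpha=1$, $|f'(0)|\leq1$ and $|u_0|\leq1/C_*$. In particular, $V$ is Lipschitz with constant $C/C_*$. Let $T$ be any time for which \eqref{eq:bound} holds. Take $k=0$, $\theta=1/2$ and $C_1=2C+1$ in Lemma \ref{lem:point}, where $C$ is the constant in \eqref{eq:UV}. If $C_*$ is large in terms of the resulting $\Lambda$, the hypotheses hold at every point. Hence $|u_h|\leq1/2$ on $[0,T]$. By continuity, \eqref{eq:bound} holds for all $T$. This proves the first assertion of Theorem \ref{thm:main}.

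\section{The convergence rate}\label{sec:rate}

In this section constants may also depend on $T$ and ${\rm TV}(u_0)$. We write $B(x,r)=(x-r,x+r)$, and measures of periodic sets are taken over one period. Fix a level $N$ with
\[
\sigma:=K^7\tau_N\leq T/2,\qquad\text{and put}\qquad T^*=T+\sigma,\qquad t_0=T-\sigma .
\]
Then $n(t_0),n(T)\geq N$ and $\ell_N\leq Ts_N$. For each $y$, let $x_*=x_*(y)$ be the smallest minimum point of $\Phi(\cdot,0)$, and let $k_*=k(x_*,0)$. The ray of $(x_*,0)$ is a characteristic of the exact solution. Let $X_0$ be a minimum point of $\Phi(\cdot,t_0)$, and let $z_0$ be the foot of $(X_0,t_0)$.

\subsection{Most computed characteristics are close to exact ones}

\begin{lemma}\label{lem:feet}
For all $y$ outside a periodic Borel set of measure at most $C\tau_N$, we have $|z_0-x_*|\leq Cs_N$.
\end{lemma}

\begin{proof}
Suppose that $d=|z_0-x_*|\geq C_2s_N$, where $C_2$ is large. The constants $C$ below do not depend on $C_2$. Put
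\[
\Omega(r)=r+\osc_{B(x_*,2r)}u_0 .
\]
We claim that $\Phi(\cdot,0)$ is almost minimal at a second, distant point: there are $r\geq d$ and $z$ with
\begin{equation}\label{eq:second}
|z-x_*|\geq r/2,\qquad\Phi(z,0)\leq\uP(0)+Ch\,\Omega(r)^{1-1/p}.
\end{equation}
Let $n_*$ be the largest level with $s_{n_*}\geq\min\{1,\Omega(d)\}$. Then $n_*\leq N$ and $s_{n_*}\leq2^p\Omega(d)$.

\smallskip
\emph{Step 1: the exact characteristic.} As $x_*$ is a minimum point, $k_*$ lies between the one-sided limits of $u_0$ at $x_*$. So $|u_0-k_*|\leq2s_{n_*}$ on $B(x_*,2d)$, which contains $B(x_*,2\ell_{n_*})$. Thus $(x_*,0)$ is $n_*$-regular with slope $k_*$. By Lemma \ref{lem:forward} and \eqref{eq:curv},
\begin{equation}\label{eq:step1}
\uP(t_0)\leq\uP(0)+C\delta_{n_*}.
\end{equation}

\smallskip
\emph{Step 2: late times.} Start at $(X_0,t_0)$ and apply Algorithm \ref{alg:move} with the levels $n(t)$, as long as $t\geq K^7\tau_{n_*}$. Let $n_*\leq j\leq N$, and consider the moves which start at times $t\geq K^7\tau_j$. Their levels are at least $j$. By \eqref{eq:count}, their steps raise $\Phi$ by at most $C\delta_j$ in total. They end at a time $t'$ with $n(t')\geq j-1$, where $\uP(t')\geq\uP(t_0)-C\delta_j$ by Lemma \ref{lem:min}. Hence the sum of $\delta_n$ over their jumps is at most $C\delta_j$.

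Take first $j=N$. By \eqref{eq:moves}, a jump of level $n\geq N$ moves the foot by at most $C\ell_n/\tau_n=C\delta_n/\ell_n\leq C\delta_n/\ell_N$. Together these jumps move it by at most $Cs_N$. For $j<N$, the moves which start in $[K^7\tau_j,K^7\tau_{j+1})$ have level $j$. So at most $C$ of them are jumps. As $T^*-t\geq T$ there, each moves the foot by at most $C\ell_j$.

We thus reach a point with time less than $K^7\tau_{n_*}$, whose foot $z'$ satisfies
\begin{equation}\label{eq:step2}
|z'-z_0|\leq Cs_N .
\end{equation}
By \eqref{eq:step1}, $\Phi\leq\uP(0)+C\delta_{n_*}$ at this point.

\smallskip
\emph{Step 3: early times.} Continue with a different rule. Begin with the level $n_*$. Before each move, lower the current level one unit at a time until the cylinder is admissible. The level is never raised. Let $(z,0)$ be the end point and let $l$ be the last level.

A level $n<n_*$ is used only after level $n+1$ has failed to be admissible, hence only at times $t\leq4\Theta\tau_{n+1}$. So there are again at most $C$ steps of each level, and
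\begin{equation}\label{eq:step3}
\Phi(z,0)-\uP(0)+\sum_{\text{jumps of Step 3}}\delta_n\leq C\delta_l .
\end{equation}
Put $r=\max\{d,|z-x_*|\}$. We show that
\begin{equation}\label{eq:sl}
s_l\leq C\,\Omega(r).
\end{equation}
This is clear if $l=n_*$. Otherwise, let $z_1$ be the foot of the point at which level $l$ was adopted. The cylinder of level $l+1$ was not admissible there, so $|u_0-k(z_1,0)|>s_{l+1}/K^2$ somewhere within distance $C\ell_l$ of $z_1$. By \eqref{eq:step3} there are at most $C$ jumps of level $l$, so $|z-z_1|\leq C\ell_l$.

Let $\rho=C_3\ell_l$ with $C_3$ large. The essential infimum of $|\Phi_x(\cdot,0)|$ on $B(z,\rho)$ is at most $C\delta_l/\rho$, unless $\Phi_x(\cdot,0)$ changes sign there. Otherwise \eqref{eq:step3} would force $\Phi(\cdot,0)$ below its minimum. Now $\Phi_x(\cdot,0)=u_0-k(\cdot,0)$, and $k(\cdot,0)$ is Lipschitz with constant $C$. In either case we obtain
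\[
\frac{s_{l+1}}{K^2}\leq\osc_{B(z,\rho)}u_0+C\rho+\frac{Cs_l}{C_3}.
\]
Fix $C_3$ so that the last term can be absorbed. If $C_2$ is large, then $\rho\leq d$, and \eqref{eq:sl} follows.

Estimates \eqref{eq:step3} and \eqref{eq:sl} give the second inequality in \eqref{eq:second}. The first needs proof only if $r=d$. In that case $s_l\leq Cs_{n_*}$. A jump of Step 3 moves the foot by at most $C\ell_n\leq C\delta_n/s_{n_*}$, so \eqref{eq:step3} gives $|z-z'|\leq C\ell_l\leq Cs_N$. With \eqref{eq:step2}, we get $|z-x_*|\geq d-Cs_N\geq d/2$. This proves the claim.

\smallskip
\emph{Step 4: the exceptional set.} Round $r$ up to a number of the form $2^js_N$, $j\geq0$. Then \eqref{eq:second} holds with $r/4$ in place of $r/2$. Fix such an $r$, and partition $\R$ into intervals $I$ of length $r/8$. Let $\Omega_I$ be $r$ plus the oscillation of $u_0$ within distance $2r$ of $I$.

Let $y<y'$ both satisfy \eqref{eq:second} at this scale, with $x_*(y),x_*(y')\in I$ and with the second point on the right. Let $z$ be the second point for $y$, and $x'=x_*(y')$. Then $z-x'\geq r/8$. Write $\Phi_y$ for the function $\Phi(\cdot,0)$ associated with $y$. Its mixed derivative in $x$ and $y$ is at most $-1/(f_+T^*)$. Therefore
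\[
0\leq\Phi_{y'}(z)-\Phi_{y'}(x')\leq\Phi_y(z)-\Phi_y(x')-\frac{(y'-y)r}{8f_+T^*}\leq Ch\,\Omega_I^{1-1/p}-\frac{(y'-y)r}{8f_+T^*}.
\]
So all such $y$ lie in one interval of length $Ch\,\Omega_I^{1-1/p}/r$. The same holds when the second point is on the left.

For $y\in[0,1]$ we have $|x_*|\leq C$. If $r\leq1$, then $O(1/r)$ intervals $I$ occur and $\sum_I\Omega_I\leq C$. By H\"older's inequality, the exceptional $y$ at this scale have measure at most $Chr^{-1-1/p}$. If $r>1$, then $O(1)$ intervals occur, $\Omega_I\leq3r$, and the measure is at most $Chr^{-1/p}$. The sum over all $r=2^js_N$ is at most $Chs_N^{-1-1/p}\leq C\tau_N$.
\end{proof}

\subsection{The error at the final time}

\begin{lemma}\label{lem:local}
There is a periodic set $\Gamma_N$, whose complement has measure at most $C\tau_N$, such that
\[
\int_{B(x,\ell_N)}|u_h(\cdot,T)-u(\cdot,T)|^2\leq Cs_N^2\ell_N\qquad\text{for all }x\in\Gamma_N .
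\]
\end{lemma}

\begin{proof}
At time $T$ the exact characteristic is at $x(y)=(Ty+\sigma x_*(y))/T^*$. Let $\Gamma_N$ consist of these points, for all $y$ outside the exceptional set of Lemma \ref{lem:feet}. The function $x_*$ is nondecreasing, so $x(y')-x(y)\geq(T/T^*)(y'-y)$ for $y'>y$. Also $x(y+1)=x(y)+1$. Hence $\Gamma_N$ has measure at least $(T/T^*)(1-C\tau_N)\geq1-C\tau_N$.

Fix $x=x(y)\in\Gamma_N$. By \eqref{eq:HL}, $V(\cdot,T)-\phi(\cdot,T)$ is minimal at $x$. Since $\sigma\leq T$, the function
\[
w(\xi)=V(x+\xi,T)-V(x,T)-k_*\xi-\frac{\xi^2}{2f_-\sigma}
\]
is concave, with $w(0)=0$ and $w(\xi)\geq-\xi^2/(f_-\sigma)$. Hence $|w'(\xi)|\leq C|\xi|/\sigma$, and $|u(\cdot,T)-k_*|\leq Cs_N$ on $B(x,\ell_N)$.

It remains to compare $u_h$ with $k_*$. Put $n=N-j$, where $j$ is a large fixed integer. If $N<j$, the lemma follows from \eqref{eq:bound}, so let $n\geq0$. By Lemma \ref{lem:min}(a), $(X_0,t_0)$ is $n$-regular with slope $k_0=k(X_0,t_0)$. By Lemma \ref{lem:feet}, its ray passes within distance $C\sigma s_N\leq C\ell_N$ of $x$ at time $T$.

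Let $x'\in B(x,\ell_N)$, and define $k$ by $X_0+\sigma f'(k)=x'$. Then $|k-k_0|\leq Cs_N\leq s_n$. Let $A_0$ and $A$ be the planes of slopes $k_0$ and $k$ which agree with $\phi$ at $(X_0,t_0)$. Lemma \ref{lem:forward} provides $x_1$ with
\[
|x_1-x'|\leq\ell_n,\qquad(U-A)(x_1,T)\leq\uP(t_0)+C_L\delta_n .
\]
At $(x_1,T)$ we have $A_0-\phi\leq C\delta_N$ by \eqref{eq:curv}, and by convexity
\[
A-A_0\leq(k-k_0)\bigl(x_1-X_0-\sigma f'(k_0)\bigr)\leq C\delta_N .
\]
Lemma \ref{lem:min}(b) gives $\uP(t_0)\leq\uP(T)+C\delta_N$. These constants do not depend on $j$. For large $j$, therefore,
\[
\Phi(x_1,T)\leq\uP(T)+C_L\delta_n+C\delta_N\leq\uP(T)+\tfrac14K\delta_n .
\]
By Lemma \ref{lem:min}(a), $(x_1,T)$ is $n$-regular with slope $k(x_1,T)=k_*+O(s_N)$. Consequently
\[
\int_{B(x',\ell_n)}|u_h(\cdot,T)-k_*|^2\leq Cs_N^2\ell_N .
\]
Boundedly many intervals $B(x',\ell_n)$ cover $B(x,\ell_N)$.
\end{proof}

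\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $h$ is small. As the error is bounded, we may also assume $\gamma\leq2$. Let $N_1$ be the largest $N$ with $K^7\tau_N\leq T/2$. Then $\tau_{N_1}$ is comparable to $1$, and $s_{N_1}$ to $h^{p/(p+1)}$.

For $N\leq N_1$, let $G_N$ be the union of the intervals $B(x,\ell_N)$, $x\in\Gamma_N$. Any compact subset of a union of open intervals is covered by finitely many of them with overlap at most two. So, by Lemma \ref{lem:local}, the integral of $|u_h-u|^\gamma$ over any union of these intervals is at most $Cs_N^\gamma$ times its measure.

If such an interval meets the complement of $G_{N+1}$, then it contains no point of $\Gamma_{N+1}$, since $2\ell_N=\ell_{N+1}$. Thus $G_N\setminus G_{N+1}$ is covered by intervals whose union has measure at most $C\tau_N$. The complement of $G_0$ has measure at most $Ch$. Adding these contributions and that of $G_{N_1}$, we get
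\[
\int_0^1|u_h-u|^\gamma(x,T)\,dx\leq Ch+C\sum_{N=0}^{N_1}s_N^\gamma\tau_N\leq Ch\sum_{N=0}^{N_1}s_N^{\gamma-1-1/p}.
\]
The right side is $O(h)$ if $\gamma>1+1/p$, and $O(h^{\gamma p/(p+1)})$ if $\gamma<1+1/p$.
\end{proof}

\subsection{The rate is sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $j=\lceil h^{-p/(p+1)}\rceil$ and $u_0=(\theta/j)\sin2\pi jx$, with $\theta$ small and fixed. For small $h$ we have $jh<1/2$. Use the plane of slope $0$. By \eqref{eq:E} and \eqref{eq:Q}, the sum $\sum hu_i^2$ over a period does not increase. Hence $\sum h|P_\ip|\leq C\theta^2/j^2$ by \eqref{eq:cons}. Neither fact uses \eqref{eq:bound}.

On the Fourier mode $j$, the symbol of $D$ is imaginary, that of $\Delta/h$ has modulus at most $2\pi j$, and that of $H$ is $(2\sin\pi jh)^{2q}\geq(4jh)^{p+1}\geq h$. By Duhamel's formula, the $j$-th discrete Fourier coefficient of $\{u_i(T)\}$ has modulus at most
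\[
\frac\theta{2j}\bigl(\exp(-\alpha T)+C\theta T\bigr).
\]
The $j$-th Fourier coefficient of $u_h(\cdot,T)$ is no larger in modulus. The same argument for $u_t+f'(0)u_x=-f_0(u)_x$ shows that the coefficient of $u(\cdot,T)$ has modulus at least $\frac\theta{2j}(1-C\theta T)$. For small $\theta$, the two coefficients differ by a fixed multiple of $1/j$, and this bounds the $L^1$ error from below.
\end{proof}

\section{Full order away from shocks}\label{sec:smooth}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
We scale so that \eqref{eq:bound} holds. Here $u$ has the original data $u_0$. Put $v_i=u(x_i,t)$ and $w_i=u_i-v_i$, and choose $\rho_0$ so that $u$ is smooth for $|x-X(t)|\leq3\rho_0$.

On bounded sets, the primitives of $u_0$ and $u_h(\cdot,0)$ differ by $O(h)$. By \eqref{eq:HL} and \eqref{eq:UV}, $U$ is therefore within $O(h)$ of the Hopf--Lax primitive of $u$ on such sets. Apply Lemma \ref{lem:point} at each point, with the local value of $u$ as the slope. It follows that
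\begin{equation}\label{eq:unif}
w\to0\quad\text{uniformly for }|x-X(t)|\leq2\rho_0,\ \ 0\leq t\leq T .
\end{equation}

Let $k$ be the value of $u$ on the characteristic, so that $X'=a$. The flux $F^*$ has truncation error $O(h^{2q})$ \cite{LMR02}. Hence, in the region of \eqref{eq:unif},
\begin{equation}\label{eq:w}
hw_i'+(ahDw+\alpha Hw)_i=-\sum_r\beta_r(G_{i,i+r}-G_{i-r,i})+c_\ip-c_\im+O(h^{p+1}),
\end{equation}
where $G_{i,j}=\bar f_k(u_i-k,u_j-k)-\bar f_k(v_i-k,v_j-k)$. For a large constant $\Lambda$, put
\[
\varrho(t)=\rho_0\exp(-\Lambda t),\qquad\zeta=\Bigl(1-\frac{(x-X)^2}{\varrho^2}\Bigr)_+,\qquad\psi=\zeta^M,\qquad I_l=\sum h\zeta_i^{M-l}w_i^2 .
\]
Then $\psi_t+a\psi_x=-2M\Lambda(\zeta^{M-1}-\zeta^M)$. We multiply \eqref{eq:w} by $\psi_iw_i$ and sum.

Call a term \emph{harmless} if it is at most $C(I_1+h^{2p})$ for small $h$, with $C$ independent of $\Lambda$. The truncation term is harmless. By \eqref{eq:unif}, $|u_i-k|+|v_i-k|\leq C\varrho$ within $O(h)$ of the support of $\psi$. Over a stencil $\zeta$ varies by $O(h/\varrho)$. As $M$ is large, index shifts in the sums below only cost a constant factor and $O(h^{2p})$. Let $w_i^*$ be the maximum of $|w|$ over the stencil. There are three kinds of terms.

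\begin{itemize}
\item[(a)] \emph{Linear terms.} Apply Lemma \ref{lem:algebra} to $w$. In $\mathcal R$, use Young's inequality for $m=1$, and bound $\Delta^m\psi$ by second differences for $m\geq2$. Up to harmless terms, $\mathcal R$ and the error from replacing $D\psi$ by $\psi_x$ are at most
\[
\alpha\sum\psi(\Delta^qw)^2+C\sum h\,(h\varrho^{-2})\zeta^{M-2}w^2 .
\]
The first sum cancels against the dissipation. The second is harmless, because $h\varrho^{-2}\zeta^{M-2}\leq\zeta^{M-1}+(h\varrho^{-2})^{M-1}$.

\item[(b)] \emph{Transport.} Summation by parts gives the sums $\sum_i(\psi_jw_j-\psi_iw_i)G_{i,j}$, $j=i+r$. Since $|G_{i,j}|\leq C\varrho w_i^*$, the part $\sum(\psi_j-\psi_i)w_jG_{i,j}$ is harmless. Let
\[
\Pi_i=\int_0^{w_i}\bigl(f_k(v_i-k+z)-f_k(v_i-k)\bigr)\,dz,\qquad\text{so that }|\Pi_i|\leq C\varrho w_i^2 .
\]
The definition of $\bar f_k$ and $v_j-v_i=O(h)$ give $(w_j-w_i)G_{i,j}=\Pi_j-\Pi_i+O(h(w_i^*)^2)$. After another summation by parts, the remaining part is harmless too.

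\item[(c)] \emph{ENO diffusion.} The ENO jump is a bounded combination of neighboring $p$-th differences \cite{FMT13}. Hence $|c_\ip|\leq C|\Delta u_i|(w_i^*+h^p)$. Its contribution is
\[
-\sum\Delta\psi_i\,w_{i+1}c_\ip-\sum\psi_i\,\Delta w_i\,c_\ip .
\]
The first sum is harmless, since $|\Delta u_i|\leq C\varrho$. If $|\Delta w_i|>|\Delta v_i|$, then $\Delta w_i$ has the sign of $\Delta u_i$, and the sign property gives $\Delta w_i\,c_\ip\geq0$. At all other indices $|\Delta u_i|\leq Ch$. So the second sum is harmless.
\end{itemize}

We have shown that
\[
\tfrac12I_0'\leq-M\Lambda(I_1-I_0)+C(I_1+h^{2p}).
\]
Choose $\Lambda\geq C/M$. Since $I_0(0)=0$, Gronwall's inequality gives $I_0(T)\leq Ch^{2p}$. The theorem follows with $\rho=\varrho(T)/2$.
\end{proof}

\section{Conclusions}

For a uniformly convex flux and data of bounded variation, the schemes \eqref{eq:scheme} converge in $L^1$ at the rate $p/(p+1)$, and this rate cannot be improved. It is the rate known for linear transport, so shocks and their interactions cause no further loss. Along characteristics which avoid the singularities, the full order $p$ is retained. The stability information used in the proof is the balance of the square entropy. The sign property and the jump bound of \cite{FMT13} allow ENO diffusion to be added without affecting the rate.

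The results have definite limits. Linear dissipation is needed in Lemmas \ref{lem:key} and \ref{lem:forward}, and the nonlinear dissipation must be quadratically small. The original TeCNO flux, which has $\alpha=0$ and an ENO coefficient of order one, is therefore not covered. Below the threshold \eqref{eq:alpha}, our estimates depend on a bound for $u_h$. We have not treated time discretization. Finally, the argument relies on \eqref{eq:quartic} and on the Hopf--Lax formula, so nonconvex fluxes, several space dimensions and systems will require other ideas.

\begin{thebibliography}{99}

\bibitem{BTW75} P. Brenner, V. Thom\'ee and L. B. Wahlbin, \emph{Besov Spaces and Applications to Difference Methods for Initial Value Problems}, Lecture Notes in Math. 434, Springer, 1975.

\bibitem{CF20} N. Chatterjee and U. S. Fjordholm, Convergence of second-order, entropy stable methods for multi-dimensional conservation laws, \emph{ESAIM Math. Model. Numer. Anal.} 54 (2020), 1415--1428.

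\bibitem{Daf77} C. M. Dafermos, Generalized characteristics and the structure of solutions of hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} 26 (1977).

\bibitem{DOW04} C. De Lellis, F. Otto and M. Westdickenberg, Minimal entropy conditions for Burgers equation, \emph{Quart. Appl. Math.} 62 (2004), 687--700.

\bibitem{Eva10} L. C. Evans, \emph{Partial Differential Equations}, 2nd ed., Amer. Math. Soc., 2010.

\bibitem{Fjo16} U. S. Fjordholm, Stability properties of the ENO method, arXiv:1609.04178.

\bibitem{FMT12} U. S. Fjordholm, S. Mishra and E. Tadmor, Arbitrarily high-order accurate entropy stable essentially nonoscillatory schemes for systems of conservation laws, \emph{SIAM J. Numer. Anal.} 50 (2012), 544--573.

\bibitem{FMT13} U. S. Fjordholm, S. Mishra and E. Tadmor, ENO reconstruction and ENO interpolation are stable, \emph{Found. Comput. Math.} 13 (2013), 139--159.

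\bibitem{HEOC87} A. Harten, B. Engquist, S. Osher and S. R. Chakravarthy, Uniformly high order accurate essentially non-oscillatory schemes, III, \emph{J. Comput. Phys.} 71 (1987), 231--303.

\bibitem{Hed68} G. W. Hedstrom, The rate of convergence of some difference schemes, \emph{SIAM J. Numer. Anal.} 5 (1968).

\bibitem{Kuz76} N. N. Kuznetsov, Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation, \emph{USSR Comput. Math. Math. Phys.} 16 (1976), 105--119.

\bibitem{LO18} X. Lamy and F. Otto, On the regularity of weak solutions to Burgers' equation with finite entropy production, \emph{Calc. Var. Partial Differential Equations} 57 (2018).

\bibitem{LMR02} P. G. LeFloch, J. M. Mercier and C. Rohde, Fully discrete, entropy conservative schemes of arbitrary order, \emph{SIAM J. Numer. Anal.} 40 (2002), 1968--1992.

\bibitem{LW26} Z. Li and K. Wu, Structure of ENO entropy dissipation: parity dichotomy for the ENO--TV conjecture and shift cohomology, arXiv:2607.19283.

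\bibitem{Luc86} B. J. Lucier, A moving mesh numerical method for hyperbolic conservation laws, \emph{Math. Comp.} 46 (1986).

\bibitem{NT92} H. Nessyahu and E. Tadmor, The convergence rate of approximate solutions for nonlinear scalar conservation laws, \emph{SIAM J. Numer. Anal.} 29 (1992).

\bibitem{Pan94} E. Yu. Panov, Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy, \emph{Math. Notes} 55 (1994).

\bibitem{Sab97} F. \c Sabac, The optimal convergence rate of monotone finite difference methods for hyperbolic conservation laws, \emph{SIAM J. Numer. Anal.} 34 (1997), 2306--2318.

\bibitem{Sav07} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem{Tad87} E. Tadmor, The numerical viscosity of entropy stable schemes for systems of conservation laws, I, \emph{Math. Comp.} 49 (1987), 91--103.

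\bibitem{Tad04} E. Tadmor, Burgers' equation with vanishing hyper-viscosity, \emph{Commun. Math. Sci.} 2 (2004).

\bibitem{TT99} E. Tadmor and T. Tang, Pointwise error estimates for scalar conservation laws with piecewise smooth solutions, \emph{SIAM J. Numer. Anal.} 36 (1999).

\bibitem{TZ97} Z.-H. Teng and P. Zhang, Optimal $L^1$-rate of convergence for the viscosity method and monotone scheme to piecewise constant solutions with shocks, \emph{SIAM J. Numer. Anal.} 34 (1997), 959--978.

\bibitem{WS26} Y. Wei and C.-W. Shu, A class of high-order discontinuous-Galerkin methods satisfying infinitely many entropy conditions with provable error estimates and strong convergence for general nonlinear conservation laws, arXiv:2609.04687.

\end{thebibliography}

\end{document}
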